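\documentclass[12pt]{amsart}
\usepackage{amssymb}
\theoremstyle{plain}
\newtheorem{Thm}{}[section]
\DeclareMathOperator{\ord}{ord}
\title{Correspondences of given valence on a general curve}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\begin{abstract}
Let $C$ be a general complex curve of genus $g$ and let $k\ge 2$. We show that the least degree of a line bundle $L$ such that $L\boxtimes L$ has a non-zero section vanishing to order $k$ along the diagonal of $C\times C$ is
$$g+k\sqrt g+O(\sqrt{kg}+k),$$
with an absolute implied constant. There is a similar statement for two different line bundles. We also show that the Gaussian map of every line bundle of degree at most $g+\sqrt g+5/2$ is injective, and that $\sqrt g$ is the correct order of magnitude in this bound.
\end{abstract}

\maketitle

\section{Introduction}

Brill--Noether theory tells us in which degrees a general curve $C$ carries a linear series of given dimension. The same question can be asked for correspondences. For line bundles $L,M$ on $C$, write
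$$R_k(L,M)=H^0(C\times C,\ L\boxtimes M(-k\Delta)),$$
where $\Delta$ is the diagonal. The divisors of these sections are the effective correspondences of valence $k$. The space $R_k(L,M)$ is also the kernel of the higher Gaussian map
$$R_{k-1}(L,M)\rightarrow H^0(C,L\otimes M\otimes K_C^{k-1}).$$
For instance, the symmetric part of $R_2(L,L)$ is the space of quadratic relations among the sections of $L$. The skew part of $R_3(L,L)$ is the kernel of the Gaussian (or Wahl) map
$$\psi_L:\wedge^2H^0(C,L)\rightarrow H^0(C,K_C\otimes L^2),\qquad f\wedge h\mapsto f\,dh-h\,df .$$

Much is known about Gaussian maps for the canonical bundle and for bundles of large degree (see \cite{CHM}, \cite{CCM}, \cite{BEL}). The question of when they are injective, in particular for special bundles, goes back to Wahl (see the introduction of \cite{F}). Our purpose is to find the degrees in which $R_k(L,M)$ vanishes for {\bf all} $L$ and $M$ on a general curve. Denote by $d_k(g)$ the least degree of a line bundle $L$ with $R_k(L,L)\ne0$ on a general curve of genus $g$. Thus $d_1(g)$ is the gonality.

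Two kinds of lower bounds are known. Using limit linear series, Teixidor i Bigas \cite{T} proved that a line bundle of degree at most $g+1$ has no quadratic relations, and Farkas \cite[Theorem 1.3]{F} proved that $\psi_L$ is injective in degree at most $g+2$. The nef cone of $C\times C$ gives instead $d_k(g)\ge k\sqrt g+k$ for large $g$. This is due to Kouvidakis \cite{K} when $g$ is a square. In general it follows by \cite{CK}, \cite{R} from Nagata's conjecture, recently proved in \cite{O}. We show that, up to terms of lower order, the true value is the {\bf sum} of these two bounds.

We work over $\mathbb C$ and assume $g\ge2$.

\begin{Thm}\label{main}{\bf Theorem}
Let $C$ be a general curve of genus $g$. Let $k\ge2$ and $\chi,\chi'\ge0$ be integers, and put $\varepsilon=6\sqrt{kg}+4k$. Let $L,M$ be any line bundles on $C$ of degrees $g-1+\chi$ and $g-1+\chi'$.

1) If $(\chi+\varepsilon)(\chi'+\varepsilon)\le k^2g$, then $R_k(L,M)=0$.

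2) If $\chi>k$ and $(\chi-k)(\chi'-k)>k^2g$, then $R_k(L,M)\ne0$.
\end{Thm}

Part 2) is a dimension count, so the content lies in part 1). For small $k$ the error term $\varepsilon$ is too large, and we use a different argument.

\begin{Thm}\label{gauss}{\bf Theorem}
Let $C$ be a general curve of genus $g$ and $L$ any line bundle of degree $d$ with $R_3(L,L)\neq0$. Then $d\ge g+3$ and
$$(d-g-2)(d-g-3)\ge g .$$
In particular, $\psi_L$ is injective whenever $d\le g+\sqrt g+5/2$.
\end{Thm}

In the other direction, $\psi_L$ is never injective for $d\ge g+\sqrt{6g}+2$ (see \ref{example}).

\begin{Thm}\label{cor}{\bf Corollary}
For all $k\ge2$,
$$g+k\sqrt g-6\sqrt{kg}-4k-1<d_k(g)\le g+k\sqrt g+k .$$
Hence $d_k(g)\sim g+k\sqrt g$ as $g\to\infty$, uniformly in $k$. For $k\ge3$ the ratio $(d_k(g)-g)/(k\sqrt g)$ lies between two positive absolute constants, and it tends to $1$ when $k$ and $g$ both tend to infinity.
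\end{Thm}

We do not determine the exact coefficient of $\sqrt g$ for a fixed $k\ge3$. A count of parameters, which is only heuristic, predicts $\sqrt{(k+1)(k-2)}$.

The proofs start from the degeneration to a rational nodal curve that is used for nef cones in \cite{CK}, \cite{R}, \cite{FM}. Each node imposes multiple points on a correspondence, and it imposes gluing conditions which depend on the unknown line bundles. We use both, by moving the nodes one at a time to a fixed point. The gluing conditions produce the term $g$, through the kind of estimate on orders of vanishing found in \cite{EH} and \cite{T}. The multiple points produce the term $k\sqrt g$, through a removal of monomials similar to the reduction method of \cite{DJ}. The main point is that the two effects can be made to add up, whatever the line bundles are.

\section{The case of large valence}

Fix $k\ge2$ and the degrees $d,e$ of $L,M$. The curves on which $R_k(L,M)\neq0$ for some $L,M$ of these degrees form a closed subset of $\mathcal M_g$, by semicontinuity and the properness of the Picard varieties. We assume that this subset is all of $\mathcal M_g$ and derive numerical consequences. We first translate the assumption into a statement about polynomials.

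\begin{Thm}\label{system}{\bf Definition}
Let $K$ be an algebraically closed field of characteristic zero. Let $p_1,q_1,\dots,p_n,q_n\in K$ be algebraically independent over $\mathbb Q$. A system with nodes $(p_i,q_i)$ consists of subspaces $V\subset K[z]_{\le d}$, $W\subset K[w]_{\le e}$ and a non-zero polynomial $F(z,w)\in V\otimes W$ such that:

a) $(z-w)^k$ divides $F$;

b) for each $i$, the evaluations at $p_i$ and $q_i$ are linearly dependent on $V$, and also on $W$;

c) for each $i$, $F$ has multiplicity at least $k$ at $(p_i,q_i)$ and at $(q_i,p_i)$.

The system is symmetric if $V=W$ and $F(w,z)=\pm F(z,w)$.
\end{Thm}

\begin{Thm}\label{degen}{\bf Lemma}
Under our assumption, there is a system with $g$ nodes. If every curve of genus $g$ has a line bundle $L$ of degree $d$ with $R_k(L,L)\ne0$, there is a symmetric one.
\end{Thm}

\begin{proof}
Choose algebraically independent $p_i,q_i\in\mathbb C$. Let $X_0$ be obtained from $\mathbb P^1$ by gluing $p_i$ to $q_i$ for $i=1,\dots,g$, and let $\mathcal X$ be a smoothing of $X_0$ over $\mathbb C[[t]]$. After a base change, the generic fiber carries line bundles $L,M$ and a non-zero $\Phi\in R_k(L,M)$. Extend $L,M$ to reflexive sheaves $\mathcal L,\mathcal M$ on the normal surface $\mathcal X$.

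The completed local ring of $\mathcal X$ at the $i$-th node is
$$S=\mathbb C[[x,y,t]]/(xy-t^n)$$
for some $n\ge 1$. Let $y=t=0$ be the branch at $p_i$ and $x=t=0$ the branch at $q_i$. Every reflexive $S$-module of rank one is isomorphic to an ideal $(x,t^r)$ with $0\le r<n$, which is free only for $r=0$. Identify the completions of $\mathcal L,\mathcal M$ with $(x,t^r)$, $(x,t^s)$.

Let $D$ be the sum of the points $p_i$ over the nodes where $\mathcal L$ is not free. The pull-back of $\mathcal L$ to $\mathbb P^1$, modulo torsion, has degree $d-\deg D$. Its twist by $D$ is therefore $\mathcal O(d)$. In the notation above, this twist is generated by $1$ at $p_i$ and by $t^r$ at $q_i$. The space $H^0(\mathcal L)/tH^0(\mathcal L)$ injects into $H^0(\mathcal O(d))$. Call its image $V$, and define $W$ in the same way. Scale $\Phi$ so that it lies in $H^0(\mathcal L)\otimes_{\mathbb C[[t]]}H^0(\mathcal M)$ and is not divisible by $t$. Let $F\in V\otimes W$ be its reduction.

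Condition a) holds because $\Phi$ vanishes to order $k$ along the diagonal. For b), the two evaluations are proportional on $V$ if $\mathcal L$ is free at the node, and the evaluation at $p_i$ is zero otherwise. The same applies to $W$.

For c), take $c\in\mathbb C^*$ and let $\iota$ be the automorphism of $S$ given by $x\mapsto cy$, $y\mapsto x/c$, $t\mapsto t$. Write $\Phi=\sum f_j\otimes h_j$ and put $G=\sum f_j\,\iota(h_j)\in S$. Since $\iota$ is the identity modulo $x-cy$, the element $G$ is divisible by $(x-cy)^k$ in $S[1/t]$. Since $S/(x-cy)$ has no $t$-torsion, $G=(x-cy)^kG_1$ with $G_1\in S$.

Embed $S$ in $\mathbb C((x))[[t]]$ by $y=t^n/x$. Let $\widehat F(x,y)$ be the expansion of $F$ at $(p_i,q_i)$ in the chosen coordinates and generators. Then
$$G=t^s\big(\widehat F(x,x/c)+O(t)\big),\qquad G_1=t^s\big(x^{-k}\widehat F(x,x/c)+O(t)\big).$$
As $s<n$, the coefficient of $t^s$ in any element of $S$ lies in $\mathbb C[[x]]$. So $x^k$ divides $\widehat F(x,x/c)$ for every $c$, and $F$ has multiplicity at least $k$ at $(p_i,q_i)$. Exchanging the factors gives the same at $(q_i,p_i)$.

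If $L=M$, take $\mathcal L=\mathcal M$ and choose $\Phi$ symmetric or skew.
\end{proof}

For a non-zero polynomial $F$, denote by $\ord F$ its multiplicity at the origin and by $F^{[n]}$ its homogeneous part of degree $n$. Let $I(F)$ be the union of the quadrants $(a,b)+\mathbb N^2$, taken over the monomials $z^aw^b$ that occur in $F$. Row $n$ of a subset of $\mathbb Z^2$ means the set of its points with $a+b=n$.

We shall use two elementary facts. First, let $a_1<a_2<\cdots$ and $b_1<b_2<\cdots$ be the orders of vanishing of $V$ and $W$ at $0$, and let $f_j,h_l$ be bases with these orders. If $F=\sum c_{jl}f_j(z)h_l(w)$, then
\begin{equation}\label{stair}
I(F)=\bigcup_{c_{jl}\ne0}\big((a_j,b_l)+\mathbb N^2\big),
\end{equation}
because the monomial corresponding to a minimal point of the right hand side cannot cancel. Second, if a homogeneous form $\sum c_{ab}z^aw^b$ is divisible by $(z-w)^k$, then
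\begin{equation}\label{moments}
\sum c_{ab}P(a,b)=0\quad\text{for every polynomial $P$ of degree less than $k$.}
\end{equation}
Such a form is therefore zero or has at least $k+1$ terms. This applies to each homogeneous part of $F$.

We now describe how to remove a node from a system. Suppose that $K$ has a valuation, trivial on $\mathbb Q$, with ring $\mathcal O$. The module $V\cap\mathcal O[z]$ is a direct summand of $\mathcal O[z]_{\le d}$, and so are the steps of its filtration by the order at $0$. It therefore has a basis $f_j$ with $\ord f_j=a_j$, and the reductions $\bar f_j$ are linearly independent. Their span is the {\it reduction} of $V$. Its $j$-th order of vanishing is at least $\min_{l\ge j}\ord\bar f_l$, and in particular at least $a_j$. The reduction of a non-zero polynomial is obtained by first scaling it so that its coefficients lie in $\mathcal O$ and one of them is a unit. The reduction of $F$ lies in the tensor product of the reductions of $V$ and $W$.

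Let $(p,q)$ be a node and put $u=q/p$. Let $K_0$ be the field generated by the coordinates of the other nodes. We make two reductions in succession:
\begin{itemize}
\item $(V',W',F')$ is the reduction of $(V,W,F)$ for a valuation $v$ which is trivial on $K_0(u)$ and has $v(p)>0$;
\item $(V'',W'',F'')$ is the reduction of $(V',W',F')$ for a valuation $v'$ of the residue field which is trivial on $K_0$ and has $v'(u)>0$.
\end{itemize}
These valuations exist by algebraic independence. Condition a), and conditions b), c) at the other nodes, pass to the reductions. So $(V'',W'',F'')$ is a system with one node fewer. It is symmetric if the original system was.

Parts 1) and 3) of the next lemma are the counterparts for a node of estimates proved for an elliptic component in \cite{EH} and \cite{T}.

\begin{Thm}\label{first}{\bf Lemma}
Let $N=\ord F$.

1) The $j$-th order of vanishing of $V'$ is at least $a_j+1$, except for at most one $j$, for which it is at least $a_j$. The corresponding statement holds for $W'$.

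2) There are integers $a^*,b^*$ such that, if $(a,b)\in I(F')$, $a\ne a^*$ and $b\ne b^*$, then $(a-1,b-1)\in I(F)$.

3) $\ord F'\ge N+2$.

4) For $0\le j<k$, the form $(F')^{[N+j]}$ vanishes to order at least $k-j$ at $(1,u)$ and at $(u,1)$.
\end{Thm}

\begin{proof}
By b), there are $\alpha,\beta\in\mathcal O$, one of them a unit, such that $\alpha f(p)=\beta f(pu)$ for all $f\in V$. Let $\gamma_j$ be the coefficient of $z^{a_j}$ in $f_j$. Apply the relation to $f_j$, divide by $p^{a_j}$ and reduce. This gives
$$(\bar\alpha-\bar\beta u^{a_j})\,\bar\gamma_j=0 .$$
As $u$ is transcendental over $\mathbb Q$, the equality $\bar\alpha=\bar\beta u^a$ holds for at most one integer $a$. Call it $a^*$, choosing $a^*$ arbitrarily if there is none. Then $\ord\bar f_j\ge a_j+1$ unless $a_j=a^*$. This proves 1). Define $b^*$ in the same way for $W$.

For 2), scale $F$ as above and write $F=\sum c_{jl}f_jh_l$, with $c_{jl}\in\mathcal O$. A point $(a,b)\in I(F')$ satisfies $a\ge\ord\bar f_j$ and $b\ge\ord\bar h_l$ for some $j,l$ with $c_{jl}\neq0$. If $a\ne a^*$ and $b\ne b^*$, it follows that $a\ge a_j+1$ and $b\ge b_l+1$. Now use (\ref{stair}).

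The lowest homogeneous part of $F'$ has at least three terms. One of them has $a\ne a^*$ and $b\neq b^*$, so 3) follows from 2).

For 4), the polynomial $z^{-N}F(z,zs)\in\mathcal O[z,s]$ has multiplicity at least $k$ at $(p,u)$. Its reduction is $\sum_j z^j(F')^{[N+j]}(1,s)$, which therefore has multiplicity at least $k$ at $(0,u)$. This is the assertion at $(1,u)$. The one at $(u,1)$ follows by exchanging the variables.
\end{proof}

\begin{Thm}\label{second}{\bf Lemma}
Let $0\le j<k$ and let $(a,b)$ be a point of row $N+j$ of $I(F'')$. Then row $N+j$ of $I(F')$ contains $(a,b)$ and at least $k-j$ further points on each side of it.
\end{Thm}

\begin{proof}
Assume first that $z^aw^b$ occurs in $F''$. Scale $F'$ as in the definition of $F''$ and write
$$(F')^{[N+j]}(1,s)=\sum_{l\in J}c_ls^l,$$
where $J$ is the set of second coordinates in row $N+j$ of $I(F')$. Then $v'(c_l)\ge0$ for all $l$ and $v'(c_b)=0$. Suppose that fewer than $k-j$ elements of $J$ are smaller than $b$. Apply the operator
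$$\prod_{l\in J,\ l<b}\Big(s\frac{d}{ds}-l\Big).$$
By \ref{first} 4), the resulting polynomial vanishes at $u$. Its coefficients have non-negative valuation, and its lowest term is a non-zero integer multiple of $c_bs^b$. This is impossible because $v'(u)>0$. The zero at $(u,1)$ gives the points on the other side.

A general $(a,b)$ lies in the quadrant of a monomial $z^{a_0}w^{b_0}$ of $F''$, of degree $N+j_0$ with $0\le j_0\le j$. Take the $k-j_0$ points found on each side of $(a_0,b_0)$ and translate them by $(a-a_0,b-b_0)$.
\end{proof}

Start with the system given by \ref{degen} and remove all the nodes in turn. We obtain systems $(V_i,W_i,F_i)$ for $i=0,\dots,g$. Let $A_i$ and $B_i$ be the sets of orders of vanishing of $V_i$ and $W_i$, with $i$ subtracted from each element. Put
$$I_i=I(F_i)-(i,i),\qquad N_i=\ord F_i-2i,$$
and write $I_i(n)$ for row $n$ of $I_i$. By \ref{first} 1), the sets $A_i$, listed in increasing order, have the following property, and so do the $B_i$:
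\begin{equation}\label{drift}
\text{from $A_i$ to $A_{i+1}$, at most one term decreases, and only by one.}
\end{equation}
Since $(z-w)^k$ divides $F_i$, we have $k\le\ord F_i\le d+e-k$. With \ref{first} 3), this gives
\begin{equation}\label{orders}
k\le N_0\le N_1\le\dots\le N_g\le d+e-2g-k .
\end{equation}
In particular $d_k(g)\ge g+k$.

The hypothesis of \ref{main} 1) cannot hold for $k=2$. So, for the rest of this section, let $m=k-2\ge1$, $d=g-1+\chi$ and $e=g-1+\chi'$. Denote by $\ell(n)$ the number of integer points in row $n$ of the rectangle $[0,\chi)\times[0,\chi')$. The sets $A_i,B_i$ need not be intervals, since the line bundles are arbitrary. The next lemma bounds the effect of this.

\begin{Thm}\label{rows}{\bf Lemma}
If $n<N_i+m$, then $|I_i(n)|\le\ell(n)+6\sqrt{mg}+2m$.
\end{Thm}

\begin{proof}
By (\ref{stair}), every point of $I_i(n)$ lies in the quadrant of a point $(a_0,b_0)\in A_i\times B_i$ with $a_0+b_0\ge N_i$. Hence $I_i(n)\subset\widetilde A\times\widetilde B$, where
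$$\widetilde A=A_i+\{0,\dots,m-1\},\qquad \widetilde B=B_i+\{0,\dots,m-1\}.$$
It is enough to show that at most $3\sqrt{mg}+m$ elements of $\widetilde A$ lie outside $[0,\chi)$, as the same proof applies to $\widetilde B$.

The elements of $A_0$ are non-negative and those of $A_g$ are at most $\chi-1$. So (\ref{drift}) gives
$$\sum_{a\in A_i}\max(-a,0)\le i,\qquad \sum_{a\in A_i}\max(a-\chi+1,0)\le g-i .$$
For any real $T>0$, at most $i/T$ elements of $A_i$ are smaller than $-T$. Thus $\widetilde A$ has at most $T+mi/T$ negative elements. Minimizing over $T$, it has at most $2\sqrt{mi}$. Likewise, at most $(g-i)/T$ elements of $A_i$ exceed $\chi-1+T$, so $\widetilde A$ has at most $m+2\sqrt{m(g-i)}$ elements that are $\ge\chi$. Finally, $2\sqrt{mi}+2\sqrt{m(g-i)}\le3\sqrt{mg}$.
\end{proof}

We keep track of the number of points in the first $m$ non-empty rows,
$$\mu_i=\sum_{n<N_i+m}|I_i(n)| .$$

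\begin{Thm}\label{claim}{\bf Claim}
For $0\le i<g$,
$$\mu_{i+1}\le\mu_i-m(m-1)+\sum_{N_i+m\le n<N_{i+1}+m}(\ell(n)+\varepsilon).$$
\end{Thm}

\begin{proof}
Let $0\le\nu<m$ and $n=N_i+\nu$. By \ref{first} 2), row $n$ of $I(F_i')-(i+1,i+1)$ has at most $|I_i(n)|+2$ points. Apply \ref{second} with $j=\nu+2$. It shows that the first $m-\nu$ and the last $m-\nu$ of these points are not in $I_{i+1}$. So, if $I_{i+1}(n)$ is not empty,
$$|I_{i+1}(n)|\le|I_i(n)|+2-2(m-\nu).$$
If $I_{i+1}(n)$ is empty, the same inequality holds with $2m$ added to the right hand side. In that case $n<N_{i+1}$, so this happens for at most $N_{i+1}-N_i$ values of $\nu$. Summing over $\nu$,
$$\sum_{n<N_i+m}|I_{i+1}(n)|\le\mu_i-m(m-1)+2m(N_{i+1}-N_i).$$
There are $N_{i+1}-N_i$ further rows counted in $\mu_{i+1}$, and we bound them by \ref{rows}. The claim follows because $6\sqrt{mg}+4m\le\varepsilon$.
\end{proof}

Add up these $g$ inequalities, bound $\mu_0$ by \ref{rows}, and use $\mu_g\ge0$. We get
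$$m(m-1)g\le\sum_{N_0\le n<N_g+m}(\ell(n)+\varepsilon).$$
The sum of all the $\ell(n)$ is $\chi\chi'$. By (\ref{orders}), there are at most $\chi+\chi'$ terms. Therefore
$$(k-2)(k-3)g\le\chi\chi'+(\chi+\chi')\varepsilon .$$
Since $\varepsilon^2>5kg$, this implies $(\chi+\varepsilon)(\chi'+\varepsilon)>k^2g$. Part 1) of \ref{main} is proved.

\section{The case of valence three and examples in higher degree}

Let now $k=3$ and $d=e$, and consider symmetric systems. Here $m(m-1)=0$, so \ref{claim} gives nothing. We replace the number of monomials by a transcendence degree. For a non-zero form $P$, let $\mathbb Q(P)$ be the field generated by the ratios of its coefficients. Denote by $\tau(F)$ the transcendence degree over $\mathbb Q$ of $\mathbb Q(F^{[N]})$, where $N=\ord F$.

\begin{Thm}\label{trdeg}{\bf Lemma}
Suppose that, on removing a node from a symmetric system, $\ord F''=\ord F+2$. Then $\tau(F'')\le\tau(F)-1$.
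\end{Thm}

\begin{proof}
By \ref{first} 3), we also have $\ord F'=N+2$. Let $H=\sum h_{ab}z^aw^b$ be the reduction of $F(pz,pw)$ for the first valuation $v$. Since $(F')^{[N+2]}\ne0$, only the degrees $N,N+1,N+2$ can occur in $H$. Moreover, $H$ is symmetric or skew, is divisible by $(z-w)^3$, and has a triple point at $(1,u)$.

With the notation of the proof of \ref{first}, put $y_a=\bar\alpha-\bar\beta u^a$. At most one $y_a$ is zero. Condition b) gives
$$\sum_ay_ah_{ab}=0\ \text{ for all }b,\qquad\sum_by_bh_{ab}=0\ \text{ for all }a.$$
So the array $(y_{a'}y_{b'}h_{a'b'})$ has zero sum along every horizontal and every vertical line. Its sum over $\{a'\le a,\ b'\le b\}$ is then equal to its sum over $\{a'>a,\ b'>b\}$. For integers $a,b$ with $a+b=N$, this reads
\begin{equation}\label{transfer}
y_ay_b\,h_{ab}=y_{a+1}y_{b+1}\,h_{a+1,b+1}.
\end{equation}

If one of $H^{[N]},H^{[N+2]}$ were zero, the other would have at most two terms by (\ref{transfer}), and would be zero too. Then $H$ would be homogeneous and $y_ah_{ab}=0$ for all $a,b$. So $H$ would have at most one term, which is impossible. Hence both forms are non-zero. It follows that $H^{[N]}$ is proportional to the reduction of $F^{[N]}$, and that $H^{[N+2]}$ is proportional to $(F')^{[N+2]}$. In particular, the field $K_1=\mathbb Q(H^{[N]})$ has transcendence degree at most $\tau(F)$. Scale $H$ so that $H^{[N]}$ has coefficients in $K_1$.

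The polynomial $z^{-N}H(z,uz)$ has degree at most two and a triple zero at $z=1$. It is therefore zero, and
$$H^{[N]}(1,u)=H^{[N+2]}(1,u)=0 .$$
Thus $u$ is algebraic over $K_1$, and also over $K_2=\mathbb Q(H^{[N+2]})$.

We check next that the point $(\bar\alpha:\bar\beta)$ is algebraic over $K_1$. Otherwise $\lambda=\bar\alpha/\bar\beta$ is transcendental over $K_1(u)$. Let $\sigma=1$ if $H$ is skew and $\sigma=2$ if $H$ is symmetric. Apply (\ref{moments}) to $H^{[N+2]}$ with $P=(b-a)^\sigma$, and substitute (\ref{transfer}). We find
$$\sum_{a+b=N,\ a<b}(b-a)^\sigma h_{ab}\,\frac{(\lambda-u^a)(\lambda-u^b)}{(\lambda-u^{a+1})(\lambda-u^{b+1})}=0 ,$$
which must be an identity of rational functions of $\lambda$. But the non-zero term with the largest $b$ has a pole at $u^{b+1}$, and no other term does. This is a contradiction.

By (\ref{transfer}), all but at most two of the coefficients of $H^{[N+2]}$ are now algebraic over $K_1$. By (\ref{moments}), so are the remaining ones. Hence $K_2$ has transcendence degree at most $\tau(F)$.

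The second valuation $v'$ is non-trivial on $K_2$, because $u$ is algebraic over $K_2$ and $v'(u)>0$. The residue field of $K_2$ therefore has strictly smaller transcendence degree than $K_2$. As $\ord F''=N+2$, this residue field contains $\mathbb Q((F'')^{[N+2]})$.
\end{proof}

\begin{Thm}\label{growth}{\bf Claim}
Remove nodes successively from any symmetric system, and put $N_i=\ord F_i-2i$ as before. Then $N_i\ge3$ and
$$i\le\binom{N_i-2}{2}.$$
\end{Thm}

\begin{proof}
We know that $3\le N_0\le N_1\le\cdots$, and we use induction on $i$. Let $N=N_i$ and let $j$ be the first index with $N_j=N$. Let $r$ be the number of elements of $A_j$ smaller than $N/2$.

By (\ref{stair}), the lowest homogeneous part of $F_j$ has at most $r$ terms $c_{ab}z^aw^b$ with $a<b$. Their coefficients satisfy the relation $\sum_{a<b}(b-a)^\sigma c_{ab}=0$, with $\sigma$ as above. All the other coefficients are rational linear combinations of these, by symmetry and by the relation $\sum c_{ab}=0$. So $\tau(F_j)\le r-2$, and \ref{trdeg} gives
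$$i-j\le r-2 .$$

By (\ref{drift}), the sum of the $r$ smallest elements of $A_j$ is at least $\binom r2-j$. They are distinct integers not exceeding $(N-1)/2$, so the sum is at most $r(N-1)/2-\binom r2$. Therefore
$$r(2r-N-1)\le2j .$$

If $N=3$, then $j=0$, so $r\le2$ and $i=0$. Let $N\ge4$. Then $j\le\binom{N-3}2+1$: this is clear if $j=0$, and otherwise it follows from the claim for $j-1$. If we had $r\ge N-1$, we would get
$$(N-1)(N-3)\le2j\le(N-3)(N-4)+2,$$
which is false. So $r\le N-2$, and
$$i\le\binom{N-3}2+1+(N-4)=\binom{N-2}2 .$$
\end{proof}

We now prove \ref{gauss}. By \ref{degen}, there is a symmetric system with $g$ nodes. Remove $i$ of them, and write $\ord F_i=2i+N$. Then exchange $0$ and $\infty$: replace each $f\in V_i$ by $z^df(1/z)$ and $F_i$ by $(zw)^dF_i(1/z,1/w)$. The result is a symmetric system with $g-i$ nodes, whose polynomial has total degree $2d-2i-N$. Remove the remaining nodes, and write the order of the final polynomial as $2(g-i)+N'$. Reduction does not increase the total degree. So, with $n=d-g$,
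$$N+N'\le2n .$$
By \ref{growth}, we have $N,N'\ge3$, and hence $n\ge3$. We also have
$$i\le\binom{N-2}2,\qquad g-i\le\binom{N'-2}2 .$$
Suppose that $g>(n-2)(n-3)$, and choose $i=\binom{n-2}2+1$. The first inequality gives $N\ge n+1$. Since $g-i\ge\binom{n-2}2$, the second, together with $N'\ge3$, gives $N'\ge n$. This contradicts $N+N'\le2n$, and \ref{gauss} is proved.

\bigskip

The following example contains part 2) of \ref{main}. It also shows that the term $\sqrt g$ in \ref{gauss} has the correct order.

\begin{Thm}\label{example}{\bf Example}
Let $C$ be any curve of genus $g$, and let $L,M$ have degrees $d=g-1+\chi$ and $g-1+\chi'$ with $\chi,\chi'>0$. Then
$$\dim R_k(L,M)\ge(\chi-k)(\chi'-k)-k^2g .$$
If $d\ge g+\sqrt{6g}+2$, then $\psi_L$ is not injective.
\end{Thm}

\begin{proof}
The space $R_0(L,M)=H^0(L)\otimes H^0(M)$ has dimension at least $\chi\chi'$. The quotient $R_j(L,M)/R_{j+1}(L,M)$ embeds in $H^0(L\otimes M\otimes K_C^j)$, whose dimension is $\chi+\chi'+(2j+1)(g-1)$. Summing over $j<k$ gives the first statement. In the same way,
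$$\dim\ker\psi_L\ge\binom\chi2-(2\chi+3g-3)=\binom{d-g-1}2-3g,$$
and this is positive in the stated range.
\end{proof}

It remains to prove \ref{cor}. We have $d_k(g)\ge g+k$ by (\ref{orders}), so \ref{main} applies with $\chi=\chi'$ and gives the two inequalities. As $g+k\sqrt g\ge2k^{1/2}g^{3/4}$, the relative error in $d_k(g)\sim g+k\sqrt g$ is $O(g^{-1/4})$, uniformly in $k$.

The two inequalities also show that the ratio $(d_k(g)-g)/(k\sqrt g)$ is at most $2$, and that it tends to $1$ when $k,g\to\infty$. They show that it is at least $1/4$ when $k\ge144$ and $g\ge400$. If $g\le400$, it is at least $1/20$, because $d_k(g)\ge g+k$. If $3\le k\le144$, it is at least $1/144$, because $d_k(g)\ge d_3(g)>g+\sqrt g$ by \ref{gauss}.

\begin{thebibliography}{CHM}

\bibitem[BEL]{BEL} A. Bertram, L. Ein, R. Lazarsfeld, {\it Surjectivity of Gaussian maps for line bundles of large degree on curves}, in Algebraic Geometry (Chicago, 1989), Lecture Notes in Math. {\bf 1479}, Springer, 1991, 15--25.

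\bibitem[CCM]{CCM} A. Calabri, C. Ciliberto, R. Miranda, {\it The rank of the 2nd Gaussian map for general curves}, arXiv:0911.4734.

\bibitem[CHM]{CHM} C. Ciliberto, J. Harris, R. Miranda, {\it On the surjectivity of the Wahl map}, Duke Math. J. {\bf 57} (1988), 829--858.

\bibitem[CK]{CK} C. Ciliberto, A. Kouvidakis, {\it On the symmetric product of a curve with general moduli}, Geom. Dedicata {\bf 78} (1999), 327--343.

\bibitem[DJ]{DJ} M. Dumnicki, W. Jarnicki, {\it New effective bounds on the dimension of a linear system in $\mathbb P^2$}, arXiv:math/0505183.

\bibitem[EH]{EH} D. Eisenbud, J. Harris, {\it A simpler proof of the Gieseker--Petri theorem on special divisors}, Invent. Math. {\bf 74} (1983), 269--280.

\bibitem[F]{F} G. Farkas, {\it Gaussian maps, Gieseker--Petri loci and large theta-characteristics}, J. Reine Angew. Math. {\bf 581} (2005), 151--173.

\bibitem[FM]{FM} M. Fulger, T. Murayama, {\it New constructions of nef classes on self-products of curves}, arXiv:2101.09827.

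\bibitem[K]{K} A. Kouvidakis, {\it Divisors on symmetric products of curves}, Trans. Amer. Math. Soc. {\bf 337} (1993), 117--128.

\bibitem[O]{O} OpenAI, {\it Nagata's conjecture for plane curves}, preprint, September 2026.

\bibitem[R]{R} J. Ross, {\it Seshadri constants on symmetric products of curves}, Math. Res. Lett. {\bf 14} (2007), 63--75.

\bibitem[T]{T} M. Teixidor i Bigas, {\it Injectivity of the symmetric map for line bundles}, Manuscripta Math. {\bf 112} (2003), 511--517.

\end{thebibliography}

\end{document}
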